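\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}
\begin{center}
{\Large\bf Hypercontractivity for Unimodular Lattices}\\[1.5\baselineskip]
Claude. Autonomous unpublished manuscript\\[1.5\baselineskip]
{\bf ABSTRACT}
\end{center}

A trigonometric polynomial whose frequencies are vectors of norm at most $m$ in a
unimodular lattice satisfies $\|f\|_p\le(2p-2)^{m/2}\|f\|_2$ for all $p\ge2$,
whatever the dimension. The exponent $m/2$ is best possible. The same holds for
every lattice having no sublattice of determinant less than 1. As a consequence, the
logarithmic Sobolev constant of every flat torus is determined to within a factor
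of $2.04$.

\section{Introduction}

The bounds on unimodular lattices in \cite{CS} come mainly from the theta series,
which counts the vectors of each norm. Here we count the linear relations among
those vectors. We show that no unimodular lattice, in any dimension, can have many
more relations than the classical bound for $\Z^n$ allows.

The {\em norm} of a vector is $v\cdot v$, and the {\em determinant} of a lattice is
that of a Gram matrix. A lattice $\La\subset\R^n$ is {\em weakly stable} if every
nonzero sublattice, of any dimension, has determinant at least 1. All integral
lattices have this property. Give the torus $\R^n/\La^*$ total measure 1, and for
$0<r\le1$ and
\[
f(x)=\sum_{v\in\La}\hat f(v)e^{2\pi i v\cdot x}\qquad\text{put}\qquad
T_rf(x)=\sum_{v\in\La}r^{v\cdot v}\hat f(v)e^{2\pi i v\cdot x}.
\]

\begin{theorem}\label{T1}
If $\La$ is weakly stable, $2\le p<\infty$ and $r^2\le 1/(2p-2)$, then
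$\|T_rf\|_p\le\|f\|_2$ for all $f$. In particular, if $\hat f(v)=0$ for
$v\cdot v>m$, then
\begin{equation}\label{bon}
\|f\|_p\le(2p-2)^{m/2}\,\|f\|_2 .
\end{equation}
\end{theorem}

For $\Z^n$ the exact condition is $r^2\le1/(p-1)$. This is Weissler's analogue
\cite{Wei} of Bonami's inequality \cite{Bon}. Thus passing from $\Z^n$ to an
arbitrary unimodular lattice costs at most a factor of 2. The exponent $m/2$ cannot
be lowered: the $m$th elementary symmetric function of
$\cos2\pi x_1,\ldots,\cos2\pi x_n$, suitably scaled, tends as $n\to\infty$ to a
Hermite polynomial of degree $m$ in a normal variable.

Here are two arithmetic consequences. Let $X$ be any set of vectors of norm at most
$m$ in an integral lattice. Taking $p=2k$ in \eqref{bon}, we find that the equation
\[
v_1+\cdots+v_k=v_1'+\cdots+v_k'\qquad(v_i,v_i'\in X)
\]
has at most $(4k-2)^{km}|X|^k$ solutions. It has $|X|^k$ with $v_i=v_i'$. Again, let
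$N_a$ be the number of vectors of norm $a$. Taking $p=3$, we find that the number of
pairs $u,v$ for which $u,v,u+v$ have norms $a,b,c$ is at most
\[
2^{a+b+c}\sqrt{N_aN_bN_c}\,.
\]
So the ordinary theta series bounds the Siegel theta series of degree 2,
independently of the dimension.

For an arbitrary lattice $\La$, let $\delta(\La)$ be the least value of
$(\det M)^{1/\dim M}$ over its nonzero sublattices $M$. Write
$\Ent g=\int g\log g-(\int g)\log\int g$, and let $K(\La)$ be the best constant in
the logarithmic Sobolev inequality
\[
\Ent|f|^2\le K(\La)\sum_{v\in\La}(v\cdot v)\,|\hat f(v)|^2 .
\]
For example $K(\Z^n)=2$ \cite{Wei}.

\begin{theorem}\label{T2}
For every lattice $\La$,
\[
1.70\ldots=\frac{4\pi}{e^2}\ \le\ \delta(\La)K(\La)\ \le\ \frac32\log10=3.45\ldots\,.
\]
\end{theorem}

The closest earlier results concern the number of short vectors, which corresponds
to $p=\infty$ and necessarily depends on $n$. Regev and Stephens-Davidowitz proved
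the reverse Minkowski theorem for weakly stable lattices \cite{RS24}, and showed that
$N_m\le2\binom{n+2m-2}{2m-1}$ for integral ones \cite{RS23}. Their conjecture that
$\Z^n$ has the largest theta series at every real argument has been verified for
unimodular lattices with $n\le32$ \cite{Kom} and for extremal ones \cite{SDS}.
Letwin, Reis and Rothvoss \cite{LRR} study stable lattices in connection with
strongly log-concave measures. Such measures are a classical source of logarithmic
Sobolev inequalities, but we do not use them. An inequality of that kind with
constant $K$ gives \eqref{bon} only with the factor $(p-1)^{Km/4}$ \cite{Gro}, so
the exponent in Theorem~\ref{T1} does not follow from Theorem~\ref{T2}.

Three ideas in the proof are borrowed. The correlation inequalities of Section 2
come from \cite{Gin}, \cite{MMP} and, for lattices, \cite{RS17}. The induction in
Section 4, in which an extremal lattice either splits or is a critical point, is
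that of \cite{SW}, \cite{RS24}. The link between operator norms and fixed points of
a recursion on a tree, used in Section 5, is familiar from \cite{GSV}. The main work
is in Section 3.

We do not know whether the factor 2 in Theorem~\ref{T1} can be removed. Nor do we
settle the conjecture just mentioned, or improve the known bounds on the minimal
norm.

\section{Gaussian weights}

Quadratic forms are identified with symmetric matrices, $A(y)=y^TAy$, and $A\le B$
means that $B-A$ is positive semidefinite.

Let $P$ be a positive definite form on a real vector space and $M$ a discrete
subgroup. We write $\E_{M+z}$ for the mean over $m\in M+z$ with weights proportional
to $e^{-P(m)}$. For every $z$ and every real linear form $\theta$,
\begin{equation}\label{twist}
\bigl|\E_{M+z}\,e^{i\theta(m)}\bigr|\le\E_M\,e^{i\theta(m)} .
\end{equation}
To see this, take $m\in M$, $m'\in M+z$ and put $u=m'+m$, $v=m'-m$. Then $(u,v)$
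runs through the pairs in $M+z$ that are congruent modulo $2M$. For real $\alpha$ we
have
\[
\sum_{m,m'}e^{-P(m)-P(m')}\bigl(\cos\theta(m)-\cos(\theta(m')-\alpha)\bigr)
=2\sum_{\mathcal C}\Bigl(\sum_{u\in\mathcal C}e^{-P(u)/2}
\sin\frac{\theta(u)-\alpha}2\Bigr)^2,
\]
where $\mathcal C$ runs through the classes of $M+z$ modulo $2M$. This proves
\eqref{twist}.

Expanding \eqref{twist} to second order shows that the variance of $\theta$ on
$M+z$ is at least its variance on $M$. Averaging over cosets gives
\begin{equation}\label{sub}
\E_{M'}\,\theta^2\le\E_M\,\theta^2\qquad\text{for }M'\subset M .
\end{equation}
Averaging \eqref{twist} over a normally distributed $\theta$ gives
\begin{equation}\label{coset}
\E_{M+z}\,e^{-A(m)}\le\E_M\,e^{-A(m)}\qquad\text{for }A\ge0 .
\end{equation}

We regard the fourth cumulant of $\E=\E_M$ as a linear functional $\kappa$ on
quartic forms. On a product of linear forms it is
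$\kappa(abcd)=\E abcd-\E ab\,\E cd-\E ac\,\E bd-\E ad\,\E bc$. Then
\begin{equation}\label{kappa}
\kappa(H^2)\ge0\qquad\text{for every real quadratic form }H .
\end{equation}
Indeed, take $m,m'\in M$ independent and $u,v$ as above. Since $u$ and $v$ are
uncorrelated, $\Cov(H(u),H(v))=2\kappa(H^2)$. Given their class modulo $2M$ they are
independent and identically distributed, so this covariance is a variance.

By a {\em Gaussian weight} on $\La$ we mean a function
\begin{equation}\label{weight}
\nu(y)=\text{const}\cdot\sum_{m\in M,\ \phi(m)=y}e^{-P(m)},\qquad \nu(0)=1,
\end{equation}
where $\phi:M\to\La$ is a surjective homomorphism. This notion does not involve the
metric on $\La$. Poisson summation shows that $0<\nu\le1$. We put
$|\nu|=\sum\nu(y)$, and write $C(\nu)>0$ for the covariance matrix of the
probability distribution $\nu/|\nu|$.

Up to normalization, a convolution of Gaussian weights is a Gaussian weight. So is
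$\nu e^{-A}$ for $A\ge0$, and
\begin{equation}\label{mono}
C(\nu e^{-A})\le C(\nu).
\end{equation}
For the derivative of $\E(u\cdot y)^2$ along $\nu e^{-sA}$ is
$-2A(Cu)-\kappa\bigl((u\cdot y)^2A(y)\bigr)$, which is at most 0 by \eqref{kappa}.

Let $\La'$ be a primitive sublattice of $\La$, and $\La''=\La/\La'$. Restricting
$\nu$ to $\La'$ gives a Gaussian weight $\nu'$. Summing $\nu$ over cosets and
normalizing gives a Gaussian weight $\nu''$ on $\La''$. A form $Q>0$ decomposes as
$Q(y)=Q'(\Pi y)+Q''(y+\La')$, where $\Pi$ is the $Q$-orthogonal projection onto the
span of $\La'$. Applying \eqref{coset} to the cosets of $\phi^{-1}\La'$ we obtain
\begin{equation}\label{split}
|\nu|=|\nu'|\,|\nu''|,\qquad |\nu e^{-Q}|\le|\nu'e^{-Q'}|\,|\nu''e^{-Q''}| .
\end{equation}
By Poisson summation the inequality also holds when $\nu,\nu',\nu''$ are identically 1.

\section{A heat flow}

An integer-valued random variable satisfies $\E y^2\ge\E|y|$. The following is an
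$n$-dimensional substitute, in which $y$ is compared with a vector of independent
coordinates, each equal to $\pm\ell$ with probability $\beta$ and to 0 otherwise.

\begin{lemma}\label{L3}
Let $\det\La=1$, and let $y$ have distribution $\nu/|\nu|$, where $\nu$ is a
Gaussian weight with $C=C(\nu)\le cI$. Suppose that $0<\beta<1$, $\ell>0$, and that
for every $A\ge0$, with eigenvalues $a_i$,
\begin{equation}\label{hyp}
\E\,e^{-A(y)}\le\prod_{i=1}^n\bigl(1-\beta+\beta e^{-\ell^2a_i}\bigr).
\end{equation}
Then $c\ge\beta\ell$.
\end{lemma}

The proof occupies this section. Let $\gamma_S$ be the density of the centered
normal distribution with covariance $S>0$. For real $b$ put
\begin{equation}\label{rho}
\rho(b,S)=\sum_{x\in\La}\E\,\gamma_S(x+by)
=\sum_{\zeta\in2\pi i\La^*}\E\,e^{S(\zeta)/2+b\,\zeta\cdot y}.
\end{equation}
This has period 1 in $b$, and $\rho(b,S)\le\rho(0,S)$.

A {\em path} is a piecewise $C^1$ family of matrices $S(\tau)>0$ with $S_\tau\ge0$.
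Its {\em $b$-length} is
\[
\int\bigl(\rho(b,S)\det S_\tau\bigr)^{1/n}d\tau .
\]
Let $D(b,\sigma)$ be the supremum of the $b$-lengths of paths with $S\le\sigma I$.
We shall prove that
\begin{align}
D(0,\sigma)&\le\sigma+O(\sqrt\sigma), \label{D1}\\
D(b,\sigma+cb)&\ge D(0,\sigma)&&(0<b<1), \label{D2}\\
D(0,\sigma)&\ge D(b,\sigma)+(\beta\ell-o(1))\,b&&(b\to0+), \label{D3}
\end{align}
the last uniformly for $1\le\sigma\le\sigma_1$, for any fixed $\sigma_1$. These
imply the lemma. By \eqref{D2} and \eqref{D3}, increasing $\sigma$ by $cb$ increases
$D(0,\sigma)$ by at least $(\beta\ell-o(1))b$. Hence
$D(0,\sigma_1)\ge(\sigma_1-1)\beta\ell/c$, and \eqref{D1} gives $\beta\ell\le c$.

\paragraph{Proof of \eqref{D1}.}
The ordered eigenvalues $s_i(\tau)$ of a path are locally Lipschitz and
nondecreasing. Their right derivatives are the diagonal entries of $S_\tau$ in a
suitable orthonormal eigenbasis of $S$. So $\det S_\tau\le\prod(s_i)_\tau$ by
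Hadamard's inequality. Consequently, if $\rho(b,S)\le\prod\omega(s_i)$ along a path
whose final eigenvalues are $\bar s_i$, H\"older's inequality shows that its
$b$-length is at most
\begin{equation}\label{had}
\prod_{i=1}^n\Bigl(\int_0^{\bar s_i}\omega(s)\,ds\Bigr)^{1/n}.
\end{equation}
Let $d$ be the covering radius of $\La$. The Voronoi cells have volume 1, so
\[
\rho(0,S)\le\int_{\R^n}\ \max_{|x-z|\le d}\gamma_S(x)\,dz
\le\prod_{i=1}^n\Bigl(1+\frac{2d}{\sqrt{2\pi s_i}}\Bigr).
\]
Now \eqref{had} gives \eqref{D1}.

\paragraph{Proof of \eqref{D2}.}
Let $\langle\,\cdot\,\rangle$ be the mean of a function of $(y,\zeta)$ with respect
to the complex weights on the right of \eqref{rho}. Let $\E'$ be the mean with
respect to the positive weights $\nu(y)\gamma_S(x+by)$, and put
$\eta=-S^{-1}(x+by)$. By Poisson summation,
\[
\langle e^{u\cdot y+z\cdot\zeta}\rangle
=e^{-S^{-1}(z)/2}\,\E'e^{u\cdot y+z\cdot\eta}.
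\]
Thus $(y,\zeta)$ and $(y,\eta)$ have the same cumulants, except that
$\langle\zeta\zeta^T\rangle=\E'\eta\eta^T-S^{-1}$. Since $(y,\eta)$ is a linear
image of a centered Gaussian on the lattice $M\oplus\La$, the odd cumulants vanish
and the fourth cumulant $\kappa$ satisfies \eqref{kappa}.

For a symmetric matrix $V$ define
\[
F(b,S,V)=\langle\xi\xi^T\rangle,\qquad\xi=y+\tfrac12V\zeta .
\]
This is the $\E'$-covariance of $y+\frac12V\eta$, minus $\frac14VS^{-1}V$. By
\eqref{sub} that covariance can only increase if $x$ ranges over $j^{-1}\La$ instead
of $\La$. As $j\to\infty$, the variables $y$ and $\eta$ become independent, with
covariances $C$ and $S^{-1}$. Therefore
\begin{equation}\label{F}
-\tfrac14VS^{-1}V\le F(b,S,V)\le C\le cI .
\end{equation}

Choose a smooth path $S_0(\tau)\le\sigma I$, $0\le\tau<\infty$, with
$(S_0)_\tau>0$ and initial velocity $C$. By approximation, its 0-length may be taken
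as close as we please to $D(0,\sigma)$. With a dot denoting $\partial/\partial b$,
consider the semilinear system
\begin{equation}\label{flow}
\begin{gathered}
S_\tau=\tfrac12\ddot S+F(b,S,\dot S)\qquad(0\le b\le1),\\
S(0,b)=S_0(0),\qquad S(\tau,0)=S(\tau,1)=S_0(\tau).
\end{gathered}
\end{equation}
The data are compatible at the corners, because $F(0,S,0)=F(1,S,0)=C$. We use the
standard local theory of semilinear heat equations with smooth nonlinearity
\cite{Lun}. There is a solution for small $\tau$, with $S_\tau$ and $\ddot S$
continuous up to the boundary. It is smooth for $\tau>0$, and it continues for as
long as $S$, $S^{-1}$ and $\dot S$ stay bounded.

Put $R=S_\tau$. Initially $R=F(b,S,0)>0$. We claim that, as long as $R>0$, the
function $\mu=(\rho\det R)^{1/n}$ satisfies
\begin{equation}\label{heat}
\mu_\tau\ge\tfrac12\ddot\mu .
\end{equation}
Write $G=\log\rho(b,S(\tau,b))$, $\xi=y+\frac12\dot S\zeta$,
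$Y=\langle\xi\zeta^T\rangle$ and $Z=\langle\zeta\zeta^T\rangle$. The matrices $Y$
and $Z$ are real. The exponent in \eqref{rho} has $\tau$-derivative
$\frac12R(\zeta)$ and $b$-derivative $\xi\cdot\zeta$. Hence
\begin{align*}
G_\tau&=\tfrac12\tr RZ,\qquad\dot G=\tr Y,\\
\ddot G&=\tfrac12\tr\ddot SZ+\tr FZ+\tr Y^2+\kappa\bigl((\xi\cdot\zeta)^2\bigr)
=\tr RZ+\tr Y^2+\kappa\bigl((\xi\cdot\zeta)^2\bigr),\\
2R_\tau&=\ddot R+\dot RY^T+Y\dot R+2YRY^T+\kappa\bigl(\xi\xi^TR(\zeta)\bigr).
\end{align*}
Let $\Psi=G+\log\det R=n\log\mu$, $U=R^{-1/2}\dot RR^{-1/2}$ and
$X=R^{-1/2}YR^{1/2}$. Then $\dot\Psi=\tr(U+X)$, and
\[
2\Psi_\tau-\ddot\Psi=\kappa\bigl(R^{-1}(\xi)R(\zeta)-(\xi\cdot\zeta)^2\bigr)
+\tr\bigl(U^2+2UX^T+2XX^T-X^2\bigr).
\]
By Lagrange's identity for the vectors $R^{-1/2}\xi$ and $R^{1/2}\zeta$, the
argument of $\kappa$ is a sum of squares of real quadratic forms in $(y,\zeta)$. The
first term is therefore nonnegative. Since $\tr X^2\le\tr XX^T$, the second is at
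least $\tr(U+X)(U+X)^T\ge\dot\Psi^2/n$. This is \eqref{heat}.

Next we show that the solution exists, with $R>0$, on any interval $[0,\tau_1]$. By
\eqref{heat} and the maximum principle, $\mu$ is bounded below by the least of its
initial and boundary values, which is positive. So $R$ cannot become singular while
the solution exists. It follows that $S\ge S_0(0)$, and by \eqref{F} that
$\ddot S\ge-2cI$. The maximum principle, applied to $u^TSu$ for each $u$, gives
\begin{equation}\label{top}
S\le\bigl(\sigma+cb(1-b)\bigr)I .
\end{equation}
For $W=S^{-1}$ we have, again by \eqref{F},
\[
W_\tau-\tfrac12\ddot W=-W(F+\dot SW\dot S)W\le0 .
\]
Hence $W\le S_0(\tau)^{-1}+kb(1-b)I$, where $k$ bounds the norm of
$(S_0^{-1})_\tau$ on $[0,\tau_1]$. Equality holds at $b=0$ and $b=1$, so
$\dot S(\tau,0)\ge-k\sigma^2I$ and $\dot S(\tau,1)\le k\sigma^2I$. Together with
$\ddot S\ge-2cI$ this bounds $\dot S$ everywhere, as required.

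Finally, both boundary values of $\mu$ equal the integrand $\mu_0(\tau)$ of the
0-length of $S_0$. By \eqref{heat},
\[
\mu(\tau,b)\ge\int_0^\tau\mu_0(\tau-s)\,e_b(s)\,ds,
\]
where $e_b$ is the probability density of the time at which Brownian motion started
at $b$ leaves $[0,1]$. Integrating over $\tau$ shows that the $b$-length of the path
$S(\cdot,b)$ is at least the 0-length of $S_0$. With \eqref{top} this proves
\eqref{D2}.

\paragraph{Proof of \eqref{D3}.}
Fix $0<\ep<\ell$. Since
$\int_0^\infty(2\pi s)^{-1/2}(1-e^{-\ell^2b^2/2s})\,ds=\ell b$, there is a $J>1$,
independent of $b$, such that
$\omega_b(s)=(2\pi s)^{-1/2}(1-\beta+\beta e^{-\ell^2b^2/2s})$ satisfies
\begin{equation}\label{omega}
\int_0^{\bar s}\omega_b(s)\,ds\le\sqrt{2\bar s/\pi}-\beta(\ell-\ep)b
\qquad\text{for }\bar s\ge Jb^2 .
\end{equation}

We first show that there is a $\vartheta>0$ such that, for small $b$,
\begin{equation}\label{loss}
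\rho(0,S)\ge(1+\vartheta)^n\rho(b,S)
\end{equation}
whenever $S\le\sigma_1I$ has an eigenvalue at most $Jb^2$. We have
$\rho(b,S)/\rho(0,S)=\E\chi(by)$, where
\[
\chi(z)=\sum_{x\in\La}\gamma_S(x+z)\Big/\sum_{x\in\La}\gamma_S(x)
\]
is the characteristic function of a symmetric distribution. Let $u$ be a unit
eigenvector for the small eigenvalue, so that
\[
S^{-1}(z)\ge\frac{(u\cdot z)^2}{2Jb^2}+\frac{|z|^2}{2\sigma_1}.
\]
Some member $v$ of a fixed basis of $\La$ has $|u\cdot v|$ bounded below by a
positive constant depending only on $\La$. If $k_0b|v|\le1$, then
\[
\sum_{k=1}^{k_0}\chi(kbv)\le\sum_{x\in\La}e^{-\max(|x|-1,0)^2/4\sigma_1}
\sum_{k\in\Z}e^{-(u\cdot x/b+k\,u\cdot v)^2/4J}\le K_1,
\]
with $K_1$ independent of $b$, $S$ and $k_0$. Take $k_0=\lceil2K_1\rceil$. Then
$\chi(kbv)\le\frac12$ for some $k\le k_0$. From
$1-\cos k\alpha\le k^2(1-\cos\alpha)$ we get $\chi(bv)\le1-1/(2k_0^2)$. As
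$\chi\le1$ and $y=v$ has positive probability, \eqref{loss} follows.

Now take any path with $S\le\sigma I$. By adding straight segments we may assume
that it starts below $b^2I$ and ends at $\sigma I$. Let $S_1$ be the first point at
which the least eigenvalue is $Jb^2$, and let $L$ be the $b$-length of the part
before $S_1$. After $S_1$ the 0-length is at least the $b$-length. So it suffices to
find a path ending at $S_1$ whose 0-length is at least
$L+\beta(\ell-\ep)b-o(b)$.

If $L\ge\ell b/\vartheta$, the given path will do, by \eqref{loss}. Otherwise we use
the segment $\tau S_1$, $0<\tau\le1$. Since $\rho(0,S)\ge\gamma_S(0)$, its 0-length
is at least
\[
L_0=\sqrt{2/\pi}\,(\det S_1)^{1/2n}.
\]
There is a constant $J'$ such that $L_0\ge(\ell/\vartheta+\ell)b\ge L+\ell b$ if
$S_1$ has an eigenvalue exceeding $J'b^2$.

In the remaining case $S\le J'b^2I$ before $S_1$. The terms $x\ne0$ in \eqref{rho}
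then contribute at most
\[
\gamma_S(0)\sum_{x\ne0}\E\,e^{-|x+by|^2/2J'b^2}=o(\gamma_S(0)),
\]
by dominated convergence. Applying \eqref{hyp} with $A=\frac12b^2S^{-1}$ to the term
$x=0$, we get $\rho(b,S)\le(1+o(1))\prod\omega_b(s_i)$. By \eqref{had},
\eqref{omega} and the superadditivity of the geometric mean,
\[
L\le(1+o(1))\bigl(L_0-\beta(\ell-\ep)b\bigr).
\]
Here $L_0=O(b)$. Since $\ep$ is arbitrary, this completes the proof of \eqref{D3},
and of Lemma~\ref{L3}.

\section{Bounds}

We now keep the group $\La=\Z^n$ fixed and let its metric $Q$ vary over the closed
set of weakly stable forms. Each of the three bounds below is proved by induction on
$n$, the case $n=0$ being trivial. We use the following two remarks.

(i) An unbounded sequence of forms $A_j\ge0$ has a subsequence along which $A_j(y)$
is bounded for each $y$ in some primitive sublattice $\La'\ne\La$, and tends to
infinity for all other $y$.

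(ii) Let $Q$ be weakly stable. If a primitive sublattice $\La'\ne0,\La$ has
determinant 1, then $Q'$ and $Q''$ are weakly stable, and we say that $Q$
{\em splits}. If $Q$ does not split, then every form near $Q$ of determinant at least
1 is weakly stable, since only finitely many sublattices have determinant at most 2.

\begin{lemma}\label{L4}
If $\nu$ is a Gaussian weight on a weakly stable lattice and $C(\nu)<I$, then
\[
|\nu|\le\det(I-C(\nu))^{-1}.
\]
\end{lemma}

{\em Proof.} Fix $0<\ell<1$. Put $\varphi(c)=-\log(1-c/\ell^2)$ for $c<\ell^2$, and
$\varphi(c)=\infty$ otherwise. Let $\Phi(Q,\nu)=\sum\varphi(c_i)$, where the $c_i$
are the eigenvalues of $QC(\nu)$. It is enough to show that
$\log|\nu|\le\Phi(Q,\nu)$ and let $\ell\to1$. For any primitive sublattice,
Fischer's determinant inequality and \eqref{sub} give
\begin{equation}\label{fischer}
\Phi(Q,\nu)\ge\Phi(Q',\nu')+\Phi(Q'',\nu'').
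\end{equation}

Let $\Delta$ be the supremum of $\log|\nu e^{-A}|-\Phi(Q,\nu e^{-A})$ over $A\ge0$
and weakly stable $Q$, and suppose that $\Delta>0$. In a maximizing sequence the
$A_j$ are bounded. Otherwise by (i) the weight outside some $\La'\ne\La$ would tend
to 0, and \eqref{fischer} with the inductive hypothesis would give $\Delta\le0$. The
covariances are then bounded below, so the $Q_j$ are bounded too. Thus the supremum
is attained. After replacing $\nu$ by $\nu e^{-A}$ we may suppose that this happens
at $A=0$.

By \eqref{split}, \eqref{fischer} and induction, the maximizing $Q$ does not split.
So it is a local minimum of $\Phi(\cdot,\nu)$ subject only to $\det Q\ge1$. Since
$\varphi(c)$ and $c\varphi'(c)$ are strictly increasing, $\det Q=1$ and the $c_i$
are all equal. In coordinates where $Q=I$ we have
\[
C(\nu)=cI,\qquad \beta:=c/\ell^2\in(0,1),\qquad \log|\nu|=\Delta-n\log(1-\beta).
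\]

We verify \eqref{hyp}. Put $\psi(a)=\log(1-\beta+\beta e^{-\ell^2a})$, so that
\[
-\psi'(0)=c,\qquad\varphi(-\psi'(a))=\psi(a)-\log(1-\beta).
\]
For $\ep>0$ the function $\log|\nu e^{-A}|-\tr\psi(A)-\ep\tr A$ attains its maximum
on the cone $A\ge0$. At that point
\[
C(\nu e^{-A})=-\psi'(A)-\ep I+E,\qquad E\ge0,\quad EA=0 .
\]
This matrix preserves the kernel and the image of $A$. On the image it is at most
$-\psi'(A)$. On the kernel it is at most $cI=-\psi'(A)$, by \eqref{mono}. Hence
\[
\log|\nu e^{-A}|\le\Delta+\tr\varphi(-\psi'(A))=\log|\nu|+\tr\psi(A).
\]
So the maximum is at most $\log|\nu|$, and letting $\ep\to0$ gives \eqref{hyp}. By
Lemma~\ref{L3}, $c\ge\beta\ell=c/\ell$, a contradiction.\hfill$\Box$

\medskip
We also need an estimate for the theta series itself. Put $\beta_0=1/(4\pi-1)$ and
\[
B(t)=\log\bigl(1+\beta_0e^{-\pi(t-1)}\bigr)\quad(t\ge1),\qquad
B(t)=B(1/t)-\tfrac12\log t\quad(t\le1).
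\]
Both one-sided derivatives at $t=1$ are $-\frac14$, so $B$ is $C^1$.

\begin{lemma}\label{L5}
If $Q$ is weakly stable, then $\log\sum_ye^{-\pi tQ(y)}\le nB(t)$ for all $t>0$.
\end{lemma}

{\em Proof.} We may restrict to Minkowski-reduced forms $Q$. These are bounded below
by a fixed positive definite form, since their minima are at least 1. So the
supremum $H(t)$ of the left side is finite and convex, and tends to 0 as
$t\to\infty$.

Suppose that $H(t)>nB(t)$. By (i), \eqref{split} and induction, the supremum is
attained at a form that does not split. By (ii) this form has determinant 1, and the
weight $e^{-\pi tQ}$ has covariance $cI$ in coordinates where $Q=I$. The dual form
is weakly stable as well, so by Poisson summation the positive part of $H-nB$ is
invariant under $t\mapsto1/t$.

Therefore $H-nB$ has a positive global maximum at some $t\ge1$. Differentiating in
$t$ there, with the maximizing $Q$ fixed, gives $\pi c=-B'(t)$, that is
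$1-c=e^{-B(t)}$. Lemma~\ref{L4} now says that $H(t)\le nB(t)$, a
contradiction.\hfill$\Box$

\begin{lemma}\label{L6}
If $\nu$ is a Gaussian weight, $Q$ is weakly stable and $t>0$, then
\[
\log|\nu e^{-\pi tQ}|\le\lambda(t)\log|\nu|,
\]
where $\lambda(t)$ depends only on $t$, and $\lambda(t)<e^{0.671-\pi t}$.
\end{lemma}

{\em Proof.} Let $g(x)=(1-e^{-x})/x=\int_0^1e^{-ux}du$, a decreasing function, and
define
\[
\lambda(t)=\exp\Bigl(-\pi\int_0^tg(B(s))\,ds\Bigr).
\]
This time let $H(t)=\sup_Q\log|\nu e^{-\pi tQ}|$. It is convex, and at most
$\log|\nu|$. Since $\nu\le1$, it is also at most $nB(t)$.

Wherever $H(t)>\lambda(t)\log|\nu|$, we see from (i), \eqref{split} and induction
that the supremum is attained at a form that does not split. The covariance there is
again of the form $cI$. By Lemma~\ref{L4} (or trivially, if $c\ge1$),
\[
nc\ge n(1-e^{-H/n})=g(H/n)H\ge g(B)H .
\]
At points where $H$ is differentiable we have $H'=-\pi nc$. So $H/\lambda$ is
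nonincreasing on any interval where it exceeds $\log|\nu|$. It is continuous for
$t>0$, and its upper limit at 0 is at most $\log|\nu|$. Hence there is no such
interval.

It remains to estimate $\log\lambda(t)+\pi t\le\pi\int_0^\infty(1-g(B(s)))\,ds$.
Write $B=B_0+B_1$, with $B_0(s)=\max(0,-\frac12\log s)$. Then
\[
\int_0^\infty(1-g(B_0))\,ds=\int_0^1\!\!\int_0^1(1-s^{u/2})\,ds\,du
=1-2\log\tfrac32<0.1891,
\]
\[
\int_0^\infty B_1\,ds\le\beta_0\int_1^\infty e^{-\pi(s-1)}(1+s^{-2})\,ds
\le\beta_0\Bigl(\frac1\pi+\frac1{\pi+1}\Bigr)<0.0484 .
\]
Since $|g'|\le\frac12$, the required quantity is less than
$\pi(0.1891+0.0242)<0.671$.\hfill$\Box$

\section{Hypercontractivity}

We can now prove Theorem~\ref{T1}. Write $a=0.671$. Suppose first that $p\ge3$ is an
integer and that
\[
r^2=e^{-\pi t}\le e^{-a}/(p-1),\qquad\text{so that}\qquad(p-1)\lambda(t)<1 .
\]
Define Gaussian weights by $\nu_1(v)=e^{-\pi t\,v\cdot v}$ and
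\[
\nu_{j+1}(v)=e^{-\pi t\,v\cdot v}\,\nu_j^{*(p-1)}(v)\big/\nu_j^{*(p-1)}(0),
\]
where the exponent denotes a convolution power. The denominator is at least 1. So
Lemma~\ref{L6} gives $\log|\nu_{j+1}|\le(p-1)\lambda(t)\log|\nu_j|$, and therefore
\begin{equation}\label{die}
\nu_j(v)\to0\qquad\text{for every }v\ne0 .
\end{equation}

The operator $T_r:L^2\to L^p$ is convolution with a smooth positive kernel. It is
compact, and attains its norm at some $f\ge0$. The Euler--Lagrange equation says
that $f$ is a positive multiple of $T_r((T_rf)^{p-1})$. Hence $h=T_rf>0$ satisfies
\begin{equation}\label{fix}
h=\text{const}\cdot T_r^2(h^{p-1}).
\end{equation}

Write $\nu_j$ in the form \eqref{weight}, with $M_1=\La$ and $M_{j+1}$ the direct
sum of $p-1$ copies of $M_j$. For a real linear form $\theta$ on $M_j$, let
$\nu_j^\theta(v)$ be the same sum with a factor $e^{i\theta(m)}$ inserted. We claim
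that, for every $j$, the sequence $\hat h$ is an integral of the sequences
$\nu_j^\theta$ against a finite positive measure on the $\theta$'s.

For $j=1$ this is \eqref{fix}, which expresses $h$ as a positive mixture of
translates of the kernel of $T_r^2$. To pass from $j$ to $j+1$, substitute the
representation into each of the $p-1$ factors on the right of \eqref{fix}. This
proves the claim.

Now \eqref{twist}, applied to the kernel of $M_j\to\La$ and its cosets, gives
$|\nu_j^\theta(v)|\le\nu_j(v)\,\nu_j^\theta(0)$. Consequently
\[
|\hat h(v)|\le\nu_j(v)\,\hat h(0)\qquad\text{for all }j .
\]
By \eqref{die}, $h$ is constant. Then $f$ is constant, and the norm of $T_r$ is 1.

For other $p$ we apply Stein's interpolation theorem \cite{Ste} to the analytic
family $T_{e^{-z}}$, which is unitary on $L^2$ for imaginary $z$. It shows that the
pairs $(1/p,\ \log r^{-2})$ for which $T_r:L^2\to L^p$ is a contraction form a
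convex set. Put $w(x)=\log(1/x-1)$. We know that this set contains $(\frac12,0)$ and
the points $(1/k,\ w(1/k)+a)$ for $k=3,4,\ldots$\,.

Since $w''(x)\le x^{-2}$, at a fraction $u$ of the way from $1/k$ to $1/(k+1)$ the
chord of $w$ exceeds $w$ by at most $u(1-u)/(2k^2)$. The polygon through our points
therefore exceeds $w$ by at most $au+u(1-u)/8\le a$ when $k=2$, and by at most
$a+1/72$ when $k\ge3$. Both numbers are less than $\log2$. Decreasing $r$ preserves
the contraction, so the first assertion of Theorem~\ref{T1} follows. Applying it to
$T_r^{-1}f$ gives \eqref{bon}.

Finally we prove Theorem~\ref{T2}. By rescaling we may take $\delta(\La)=1$, so that
$\La$ is weakly stable. Interpolate between $p=2$, $r=1$ and $p=6$, $r^2=1/10$. This
gives $\|T_rf\|_p\le\|f\|_2$ for
\[
1/p=\tfrac12-\tfrac u3,\qquad r=10^{-u/2},\qquad0\le u\le1 .
\]
Differentiating at $u=0$, as in \cite{Gro}, we obtain
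\[
\tfrac13\Ent|f|^2\le\tfrac12\log10\,\sum_v(v\cdot v)|\hat f(v)|^2,
\]
which is the upper bound.

For the lower bound choose a sublattice $M$, of dimension $k$, with $\det M=1$. Let
\[
f(x)^2=\sum_{v\in M}e^{-\pi s\,v\cdot v}e^{2\pi iv\cdot x},\qquad f>0,\quad s=e^{-2}.
\]
This is the density of a normal vector of covariance $(s/2\pi)I$ in the span of $M$,
reduced modulo $M^*$. Such a reduction increases neither the differential entropy
nor the Fisher information. Hence
\[
\Ent f^2\ge-\frac k2\log(es)=\frac k2,\qquad
\sum_v(v\cdot v)|\hat f(v)|^2\le\frac1{16\pi^2}\cdot\frac{2\pi k}s=\frac{ke^2}{8\pi},
\]
and so $K(\La)\ge4\pi/e^2$.

\end{document}
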